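# Geometrization of 3-orbifolds with parameters

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

A closed 3-orbifold is *geometric* when it carries a metric locally isometric to one of Thurston's eight models. Boileau and Porti [BP] proved that a compact connected orientable irreducible ∂-incompressible 3-orbifold which is atoroidal and acylindrical is geometric, provided it is very good and of cyclic type. These two provisos were removed by Boileau, Leeb and Porti [BLP] (see also [CHK]) and, for manifolds, by Perelman [Pe]. Kleiner and Lott [KL] gave a unified proof by Ricci flow.

Those theorems say that a certain space of metrics is non-empty. We prove that it is contractible. Let $\mathcal M(\mathcal O)$ be the space of geometric structures on $\mathcal O$, with the $C^\infty$ topology. Its points are metrics, not isotopy classes of metrics.

**Theorem 1 (Orbifold Theorem with parameters).** *Let $\mathcal O$ be a compact connected irreducible ∂-incompressible 3-orbifold, orientable or not, with arbitrary singular locus. Then $\mathcal M(\mathcal O)$ is empty or contractible. If $\mathcal O$ is orientable, atoroidal and acylindrical, then $\mathcal M(\mathcal O)$ is contractible.*

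*Remarks.* (1) When $\mathcal O$ is geometric, it follows that every smooth bundle with fibre $\mathcal O$ over a CW complex has a fibrewise geometric structure. Any such structure given over a subcomplex extends.

(2) The existence theorem is used, not reproved. Reducible orbifolds, and with them the geometry $\mathbb S^2\times\mathbb R$, are not treated.

**Definitions.** The topological terms are those of [BP]. For a non-orientable orbifold they refer to the orientation cover. We fix a metric of maximal symmetry on each of the eight models. A *geometric structure* on a compact orbifold is a metric locally isometric to a model, such that each boundary component is either locally the mirror of an isometric reflection or, in the hyperbolic case, the horospherical section along which a cusp has been removed.

A *geometric decomposition* of a closed orientable irreducible orbifold is a family of toric 2-suborbifolds isotopic to the characteristic family [BS], together with a geometric structure on each piece. The family is taken empty if the orbifold is geometric.

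"Contractible" and "homotopy equivalence" are meant in the weak sense.

The atoroidality hypothesis can also be removed.

**Theorem 2.** *The space of geometric decompositions of a closed connected orientable irreducible 3-orbifold is contractible.*

For manifolds, Theorem 1 is a form of the Generalized Smale Conjecture. That conjecture was proved by Hatcher, Ivanov, Gabai, McCullough–Soma and others, and completed by Bamler and Kleiner [Ha1, Ha2, Iv, Ga2, McS, BK1, BK2, BK3]. For orientable spherical orbifolds, Mecchia and Seppi [MeS] proved the statement on $\pi_0$, and Chow and Li [CL] proved the full statement. To our knowledge, the case of singular orbifolds was open for all six aspherical geometries. We obtain in particular:

**Corollary 1 (Smale Conjecture for hyperbolic orbifolds).** *Let $\mathcal O$ be a hyperbolic 3-orbifold of finite volume, possibly with compact geodesic boundary, whose cusps are truncated symmetrically. Then $\operatorname{Isom}(\mathcal O)\to\operatorname{Diff}(\mathcal O)$ is a homotopy equivalence.*

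An orbifold is *aspherical* if its universal cover is a contractible manifold.

**Corollary 2.** *Let $\mathcal O$ be a closed aspherical 3-orbifold with fundamental group $\Gamma$. Then $\pi_0\operatorname{Diff}(\mathcal O)\to\operatorname{Out}(\Gamma)$ is injective, and $\operatorname{Diff}_0(\mathcal O)$ is a $K(\pi,1)$ for the centre of $\Gamma$.*

Lucas [Lu] showed that the Birman–Hilden property often fails in dimension three, and asked about the irreducible case and about higher homotopy groups. For aspherical manifolds, in the smooth category, we get:

**Corollary 3.** *Let $G$ be a finite group of diffeomorphisms of a closed aspherical 3-manifold $M$, with centralizer $\operatorname{Diff}_G(M)$. Then $\pi_k\operatorname{Diff}_G(M)\to\pi_k\operatorname{Diff}(M)$ is injective for $k\ge1$. It is also injective for $k=0$ if $\pi_1M$ has trivial centre.*

All these results rest on Theorem A of Chapter I, which says that the equivariant diffeomorphisms of the universal cover of an aspherical 3-orbifold form a contractible group.

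Rotation axes are handled by drilling them out. This idea occurs in an argument of Bonahon and Siebenmann reproduced in [BP, Ch. II, Lemma 4.6], and in [MeS]. Isolated singular points are harder, because drilling them creates two-sided projective planes, which the theory of Hatcher and Ivanov excludes. For these points we prove a Smale theorem for the cone on $\mathbb{RP}^2$ and a cutting theorem based on least area surfaces. The strategy of extending a family of metrics over a disc, and following an object attached to each metric, is borrowed from [Ga2], [McS] and [BK1].

Chapter I states Theorems A and B. Chapter II deduces the results above from them. Chapter III treats the cone on $\mathbb{RP}^2$, and Chapter IV treats orbifolds without axes. Chapter V completes the proofs of Theorems A and B.

## CHAPTER I. EQUIVARIANT DIFFEOMORPHISMS

### 1. Basic definitions

Let $\mathcal O=X/\Gamma$ be a compact connected good orbifold with universal cover $X$. We set
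$$Z(\mathcal O)=\{f\in\operatorname{Diff}(X)\ :\ f\gamma=\gamma f\text{ for all }\gamma\in\Gamma,\ \ f|_{\partial X}=\mathrm{id}\}.$$
Let $\Gamma^+\subset\Gamma$ be the orientation preserving subgroup. An *axis* is a non-empty fixed set of a non-trivial element of $\Gamma^+$.

**Theorem A.** *If $\mathcal O$ is a compact aspherical 3-orbifold, then $Z(\mathcal O)$ is contractible.*

**Theorem B.** *If $\Gamma\subset O(4)$ is finite, the inclusion of its centralizer in $O(4)$ into $Z(S^3/\Gamma)$ is a homotopy equivalence.*

For $\Gamma\subset SO(4)$, Theorem B is due to Chow and Li [CL], and we use their result. Theorem A does not depend on it.

Isotopy extension and uniqueness of collars and tubular neighborhoods hold equivariantly and with parameters, and we use them freely. In particular, restriction maps are Serre fibrations. Also, diffeomorphisms fixing a surface pointwise and preserving its sides may be assumed to be the identity near it.

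### 2. Known results

**(K1)** *$Z(B)$ is contractible for every compact aspherical 2-orbifold $B$.*

For surfaces see [EE, ES]. In general, fix a metric $g_0$ of constant curvature $\le0$ with convex boundary. For $f\in Z(B)$, take the equivariant harmonic maps from $(1-u)f^*g_0+ug_0$ to $g_0$ that fix the boundary. They are diffeomorphisms [SY1]. They are unique, in the closed flat case once the mean displacement is prescribed. They join $f$ to the identity.

**(K2)** *$Z(M)$ is contractible for every compact aspherical 3-manifold $M$.*

Equivalently, relative to the boundary, the diffeomorphisms homotopic to the identity have the homotopy type of the maps homotopic to the identity. See [Wa, Ha1, Ha2, Iv] for Haken manifolds, [GMT, Ga2] for hyperbolic ones, and [Sc2, BO, McS, BK3] for the remaining Seifert manifolds.

**(K3)** *Let $U\subset D^{k+1}\times\mathcal E$ be an open set whose slices over the points of $D^{k+1}$ are contractible. Then every section of $U$ over $S^k$ extends over $D^{k+1}$.*

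This follows from [We, Lemma 2.2], since the projection of $U$ is a microfibration.

Let $V$ be a 3-manifold, $T\subset\partial V$ a compact connected aspherical surface, and $\partial T\times I\subset\partial V$ an outer collar of $\partial T$. A proper surface $S$ is *parallel* to $T$ if $S=c(T\times1)$ for an embedding $c:T\times I\to V$ extending the inclusion of $T\times0\cup\partial T\times I$.

**Lemma 2.1.** (i) *The space of surfaces parallel to $T$ is contractible.*

(ii) *If $T$, $\partial T\times I$ and $S$ bound a compact $P^2$-irreducible manifold $R$, and $\pi_1T\to\pi_1R$ is bijective, then $S$ is parallel to $T$.*

*Proof.* The embeddings $c$ form a contractible space, by uniqueness of collars. It is a principal bundle over the space in (i). The structure group fibres over $Z(T)$ with fibre $Z(T\times I)$, so it is contractible by (K1) and (K2). Part (ii) is [He, Thm. 10.2], or irreducibility when $T$ is a disc. ∎

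## CHAPTER II. PROOF OF THEOREMS 1 AND 2

In this chapter Theorems A and B are assumed. If the orbifold of Theorem 1 is geometric, then its model $\mathbb X$ is determined by its topology [Sc1] and is not $\mathbb S^2\times\mathbb R$.

### 1. Closed orbifolds

Suppose that $\mathbb X$ is contractible, and put $\mathbb I=\operatorname{Isom}(\mathbb X)$. Let $\mathcal R$ be the space of injective homomorphisms $\Gamma\to\mathbb I$ with discrete cocompact image, and let $\rho_0\in\mathcal R$. The next statement is essentially classical (compare [KLR]).

**Proposition 1.1.** *The map $\mathbb I\to\mathcal R$, $g\mapsto g\rho_0g^{-1}$, is a homotopy equivalence.*

*Proof. Case 1: $\mathbb X=\mathbb H^3$.* The map is a homeomorphism by Mostow rigidity.

*Case 2: $\mathbb X=\mathbb E^3$, $Nil$ or $Sol$.* Then $\mathbb X$ is a Lie group and $\mathbb I=\mathbb X\rtimes K$, with $K$ maximal compact in $\operatorname{Aut}(\mathbb X)$. Put $\operatorname{Aff}=\mathbb X\rtimes\operatorname{Aut}(\mathbb X)$. Given $\rho\in\mathcal R$, some normal subgroup $\Gamma_0$ of finite index is mapped to a lattice of $\mathbb X$ by both $\rho$ and $\rho_0$ [Sc1]. Isomorphisms between lattices extend uniquely to $\mathbb X$ [Sa]. So after a conjugation in $\operatorname{Aff}$ we have $\rho=\rho_0$ on $\Gamma_0$.

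The centralizer of a lattice in $\operatorname{Aff}$ is the group of right translations. Hence $\gamma\mapsto\rho(\gamma)\rho_0(\gamma)^{-1}$ is a cocycle of the finite group $\Gamma/\Gamma_0$, with values in an iterated extension of vector groups. By averaging, it is a coboundary. Thus $\rho=A\rho_0A^{-1}$, where $A\in\operatorname{Aff}$ can be chosen locally continuously in $\rho$.

Let $\Phi\subset K$ be the finite image of $\rho_0(\Gamma)$, and let $\mathcal A=\{A\in\operatorname{Aff}:A\rho_0(\Gamma)A^{-1}\subset\mathbb I\}$. Then $\mathcal A\to\mathcal R$ is a bundle with fibre $\mathbb X^\Phi$, which the exponential map identifies with a vector space. Moreover $\mathbb I\backslash\mathcal A=(K\backslash\operatorname{Aut}\mathbb X)^\Phi$ is contractible, because $K\backslash\operatorname{Aut}\mathbb X$ is $K$-diffeomorphic to a linear representation. So both maps $\mathbb I\to\mathcal A\to\mathcal R$ are equivalences.

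*Case 3: $\mathbb X=\mathbb H^2\times\mathbb R$ or $\widetilde{SL_2}$.* Each $\rho$ induces a discrete cocompact action on $\mathbb H^2$ [Sc1]. Its kernel $C$ is the largest virtually cyclic normal subgroup of $\Gamma$, so it does not depend on $\rho$. Let $c$ generate the translations in $C$, and define $\varepsilon:\Gamma\to\{\pm1\}$ by $\gamma c\gamma^{-1}=c^{\varepsilon(\gamma)}$. Let $\bar{\mathcal R}$ be the space of faithful discrete cocompact actions of $\bar\Gamma=\Gamma/C$ on $\mathbb H^2$. Teichmüller space is a cell, so the orbit map $\operatorname{Isom}(\mathbb H^2)\to\bar{\mathcal R}$ is an equivalence.

For $\mathbb H^2\times\mathbb R$, a point of $\mathcal R$ is a point of $\bar{\mathcal R}$ together with a cocycle in $Z^1(\Gamma;\mathbb R_\varepsilon)$ that is non-zero on $c$. These cocycles form two convex sets, exchanged by the reflections of $\mathbb R$. The result follows.

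For $\widetilde{SL_2}$, the group $\mathbb I$ is an extension of $\operatorname{Isom}(\mathbb H^2)$ by $\mathbb R$, and $\varepsilon$ is the orientation character of the action on $\mathbb H^2$. The line $H^2(\bar\Gamma;\mathbb R_\varepsilon)$ is spanned by the Euler class of any $\bar\rho\in\bar{\mathcal R}$. This line maps to zero in $H^2(\Gamma;\mathbb R_\varepsilon)$, since $\rho_0$ exists. So every $\bar\rho$ lifts to a homomorphism $\Gamma\to\mathbb I$. No lift kills $c$, since the Euler class is non-zero on $\bar\Gamma$. Hence all lifts lie in $\mathcal R$, and $\mathcal R\to\bar{\mathcal R}$ is an affine bundle. ∎

*Proof of Theorem 1 for closed geometric $\mathcal O$.* Suppose first that $\mathbb X=\mathbb S^3$. By de Rham's theorem [dR], equivariantly diffeomorphic orthogonal actions on a sphere are equivariantly isometric. So $\mathcal M(\mathcal O)$ is the quotient of $Z(\mathcal O)$ by the centralizer of $\Gamma$ in $O(4)$, and Theorem B applies.

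Otherwise, let $\mathcal D$ be the space of pairs $(\rho,D)$, where $\rho\in\mathcal R$ and $D:X\to\mathbb X$ is a $\rho$-equivariant diffeomorphism. Pulling back the metric makes $\mathcal D$ a principal $\mathbb I$-bundle over $\mathcal M(\mathcal O)$.

By the Ehresmann–Thurston principle [CEG], the representations near any $\rho\in\mathcal R$ are conjugate to $\rho$ by a continuous family of diffeomorphisms. So $\mathcal D\to\mathcal R$ is a bundle with fibre $Z(\mathcal O)$ over an $\mathbb I$-invariant union of components. It is onto by Proposition 1.1, and it is an equivalence by Theorem A. By Proposition 1.1 again, the fibre inclusion $\mathbb I\to\mathcal D$ is an equivalence. Hence $\mathcal M(\mathcal O)$ is contractible. ∎

### 2. Orbifolds with boundary

Suppose that $\mathbb X\ne\mathbb H^3$. Use a fixed collar to turn $\partial\mathcal O$ into mirrors, obtaining a closed orbifold $\mathcal O'$. A metric in $\mathcal M(\mathcal O)$ is smooth on $\mathcal O'$ whenever its normal collar has the same germ as the fixed one. By uniqueness of collars, both $\mathcal M(\mathcal O)$ and $\mathcal M(\mathcal O')$ are equivalent to the space of such metrics. The closed case applies.

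Suppose that $\mathbb X=\mathbb H^3$. Apply Mostow–Prasad rigidity to the double along the geodesic boundary. It shows that every structure has a unique developing map with a fixed holonomy $\rho_0$. The image is the convex hull of the limit set, minus an invariant family of horoballs. In terms of their heights, the admissible families form a convex set.

The space $\mathcal M(\mathcal O)$ fibres over this convex set. The fibre is the group $Z^{\rm fr}$ of all equivariant diffeomorphisms of $X$. These preserve each component of $\partial X$, because distinct components have distinct stabilizers. So $Z^{\rm fr}$ fibres over $\prod Z(\partial_i\mathcal O)$ with fibre $Z(\mathcal O)$. It is contractible by (K1) and Theorem A. This proves the first assertion of Theorem 1.

The second assertion follows from [BLP, Pe], which give $\mathcal M(\mathcal O)\neq\emptyset$. Note that Seifert fibered orbifolds and $I$-bundles with non-empty incompressible boundary have Euclidean or $\mathbb H^2\times\mathbb R$ structures with geodesic boundary. ∎

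### 3. Proof of Theorem 2 and of the corollaries

*Proof of Theorem 2.* By Theorem 1 we may assume that $\mathcal O$ is not geometric. By [BLP, Pe], it is then aspherical, its characteristic family $\mathcal T$ is non-empty, and the pieces $\mathcal O_j$ are geometric. The space of decompositions fibres over the space of families isotopic to $\mathcal T$. The fibre $\prod\mathcal M(\mathcal O_j)$ is contractible by Theorem 1. The base is $Z(\mathcal O)/Z_{\mathcal T}$, where $Z_{\mathcal T}$ is the stabilizer of the preimage of $\mathcal T$ in $X$. By Theorem A it remains to show that $Z_{\mathcal T}$ is contractible.

Consider the tree dual to this preimage. It has no terminal vertex, because a compact orientable 3-manifold bounded by one torus cannot be homotopy equivalent to its boundary by inclusion. It is not a line, since otherwise $\mathcal O$ would be covered by a torus bundle and would be geometric [MS].

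An element of $Z_{\mathcal T}$ moves the points of the tree a bounded distance. So it fixes all ends, and therefore acts trivially. Thus $Z_{\mathcal T}$ fibres over $\prod_{T\in\mathcal T}Z(T)$ with fibre $\prod Z(\mathcal O_j)$, and it is contractible. ∎

*Proof of the corollaries.* In Corollary 1, rigidity gives $\operatorname{Diff}(\mathcal O)=Z^{\rm fr}\rtimes\operatorname{Isom}(\mathcal O)$.

In Corollary 2, the kernel of $\operatorname{Diff}(\mathcal O)\to\operatorname{Out}(\Gamma)$ is the quotient of $Z(\mathcal O)$ by the centre of $\Gamma$.

In Corollary 3, put $Z=Z(M/G)$. The identity component of $\operatorname{Diff}_G(M)$ is $Z/(Z\cap\pi_1M)$, and $Z\cap\pi_1M$ lies in the centre of $\pi_1M$, which is $\pi_1\operatorname{Diff}(M)$. This gives the case $k\geq1$. Now let $f\in\operatorname{Diff}_G(M)$ be isotopic to the identity. It has a lift commuting with $\pi_1M$. The commutators of this lift with $\Gamma$ are central elements of $\pi_1M$. If the centre is trivial, the lift lies in the connected group $Z$. ∎

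## CHAPTER III. THE CONE ON THE PROJECTIVE PLANE

This chapter proves the following special case of Theorem A.

**Cone Theorem.** *The group $Z(D^3/\pm1)$ is contractible.*

Let $\mathcal P$ be the space of smooth spheres in $\mathbb R^3-\{0\}$ invariant under $-1$. We also view them as the projective planes that separate the ends of $(\mathbb R^3-\{0\})/\pm1=\mathbb{RP}^2\times\mathbb R$. Fix a plane $\Pi$ through the origin. Its image in $\mathbb{RP}^2\times\mathbb R$ is a one-sided vertical annulus $A$.

### 1. Lines meeting a projective plane once

**Lemma 1.1.** *Suppose that $\Sigma\in\mathcal P$ meets $\Pi$ in a finite graph. Then $A$ contains a proper embedded line that joins its two ends and meets $\Sigma/\pm1$ exactly once, transversally.*

*Proof.* Let $U_0$ and $U_\infty$ be the components of $\Pi-\Sigma$ containing $0$ and the points near infinity. Let $c_0$ be the boundary of the unbounded component of $\Pi-\overline U_0$. Let $c_\infty$ be the boundary of the component of $\Pi-\overline U_\infty$ containing $0$. These are invariant Jordan curves in $\Sigma\cap\Pi$, and $c_\infty$ does not enter the open disc of $\Pi$ bounded by $c_0$.

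We claim that $\Sigma$ is transverse to $\Pi$ at some point of $c_0\cap c_\infty$. Suppose not. Then, for each component $J$ of $c_0\cap c_\infty$, orthogonal projection maps a neighborhood of $J$ in $\Sigma$ homeomorphically onto a neighborhood of $J$ in $\Pi$. It fixes the two curves.

The map $-1$ preserves the sides of $c_0$ in $\Pi$. It exchanges the two discs bounded by $c_0$ in $\Sigma$, since it has no fixed point there. So $c_0\ne c_\infty$, and the invariant curve $c_\infty$ visits both open discs of $\Sigma-c_0$. Hence it crosses $c_0$ in $\Sigma$ along some component $J$. It then also crosses $c_0$ in $\Pi$, a contradiction.

Near a transverse point of $c_0\cap c_\infty$, the set $\Sigma\cap\Pi$ is an arc with $U_0$ on one side and $U_\infty$ on the other. In $A$, join the image of this point to the two ends through the images of $U_0-\{0\}$ and $U_\infty$. ∎

**Lemma 1.2.** *Given $m\ge1$ vertical lines in $\mathbb{RP}^2\times\mathbb R$, the elements of $\mathcal P$ meeting each of them once and transversally form a contractible space.*

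*Proof.* We may normalize the surfaces to be horizontal, at height $0$, over fixed small discs around the $m$ base points. Let $B$ be the complement of these discs in $\mathbb{RP}^2$. What remains of a surface is a two-sided copy $S\subset B\times\mathbb R$ of $B$, with $\partial S=\partial B\times0$.

The projection $S\to B$ has degree $\pm1$ with twisted coefficients, so it is onto on $\pi_1$. It is then bijective on $\pi_1$, since both groups are free of the same rank. By Lemma I.2.1(ii), $S$ is parallel to every level $B\times\{-t\}$ below it. So our space is an increasing union of open sets, each contractible by Lemma I.2.1(i). ∎

### 2. Proof of the Cone Theorem

We first show that $\mathcal P$ is contractible. Let $(\Sigma_s)_{s\in S^k}$ be a family in $\mathcal P$. Write it as the regular zero sets of a continuous family of even functions. Approximate these in $C^1$, on a large ball, by even polynomials. After this homotopy every $\Sigma_s\cap\Pi$ is a finite graph.

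By Lemma 1.1 there are a finite open cover $(U_i)$ of $S^k$ and lines $\delta_i\subset A$, vertical near infinity, such that $\delta_i$ meets $\Sigma_s$ once and transversally for all $s\in\overline U_i$.

A deleted neighborhood of $A$ is foliated by vertical annuli that double cover $A$. Push the $\delta_i$ slightly, into pairwise different annuli of this foliation. The intersection property persists. Each $\delta_i$ can now be straightened within its own annulus. So one diffeomorphism of $\mathbb{RP}^2\times\mathbb R$ makes all of them vertical.

Triangulate $S^k$ so that each simplex lies in some $U_i$. For a simplex $\sigma$, let $\mathcal P_\sigma$ consist of the surfaces meeting $\delta_i$ once and transversally whenever $\sigma\subset U_i$. These spaces are contractible by Lemma 1.2, and $\mathcal P_{\sigma'}\subset\mathcal P_\sigma$ for $\sigma'\subset\sigma$. The given family maps $\sigma$ into $\mathcal P_\sigma$. So does the constant family at a high level $\mathbb{RP}^2\times\{t\}$. By induction over the skeleta, the two families are homotopic.

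The space of odd embeddings $D^3\to\mathbb R^3$ retracts to $O(3)$. It is a principal bundle over $\mathcal P$, whose group consists of the odd diffeomorphisms of $D^3$. So this group is equivalent to $O(3)$. The same holds for the odd diffeomorphisms of $S^2$ [EE]. The fibre of the restriction map between these two groups is $Z(D^3/\pm1)$, which is therefore contractible. ∎

## CHAPTER IV. ORBIFOLDS WITHOUT AXES

In this chapter we prove Theorem A when $\Gamma^+$ acts freely. By (K2) we may assume that $\mathcal O=M/\tau$, where $M=X/\Gamma^+$ and $\tau$ is an orientation reversing involution with fixed points. The manifold $M$ is irreducible [Pe].

### 1. Removing the mirrors

The mirrors of $\Gamma$ are disjoint, and they are contractible by Smith theory. An element of $Z(\mathcal O)$ preserves each mirror. It preserves the orientations of the mirror and of $X$, hence the sides of the mirror.

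So restriction to the mirrors is a fibration whose base is contractible by (K1). Its fibre is equivalent to $Z(\mathcal O')$, where $\mathcal O'$ is the aspherical orbifold obtained by turning the mirrors into boundary.

We may therefore assume that $\tau$ has finitely many fixed points. Let $\mathcal O^\circ$ be the manifold obtained by deleting the singular points of $\mathcal O$. Its fundamental group is $\Gamma$.

### 2. Cutting along least area surfaces

Let $F\subset\mathcal O^\circ$ be a compact connected two-sided aspherical proper surface that is $\pi_1$-injective. We assume either that $\partial F\neq\emptyset$ (*bounded case*) or that $\mathcal O$ is closed (*closed case*). Choose a positive side of $F$, and let $F'$ be a nearby copy on that side.

**Proposition 2.1.** *Suppose that Theorem A holds for the pieces of $\mathcal O$ cut along any two-sided embedded surface in $\mathcal O^\circ$ homotopic in $\mathcal O$ to $F'$ relative to the boundary. Then it holds for $\mathcal O$.*

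Give $M$ a $\tau$-invariant metric with strictly convex boundary. A *minimizer* is a map of least area among those homotopic, relative to the boundary, to a given component of the preimage of $F$ in $M$. We use the following facts [SY2, MY1, FHS, HS]; see also [Ka2].

- **(L1)** Each component has a minimizer.
- **(L2)** A minimizer is an embedding transverse to $\partial M$, or, in the closed case, it may double cover an embedded surface. Two minimizers have the same image or disjoint interiors.
- **(L3)** Minimizers for a smoothly convergent sequence of metrics subconverge smoothly to a minimizer for the limit.

*Proof of Proposition 2.1.* Let $(f_s)_{s\in S^k}$ be a family in $Z(\mathcal O)$ with $f_{s_0}=\mathrm{id}$. We may assume that each $f_s$ is the identity near the boundary. Fix a metric $g$ as above. By convexity, the family $g_s=(f_s)_*g$ extends to a family of invariant metrics over $D^{k+1}$, equal to $g$ near the boundary.

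In the closed case we modify $g_s$. Let $d_s$ be the $g_s$-distance to the fixed set of $\tau$. Let $\chi\ge0$ be a cutoff function, equal to $1$ near $0$, with support so small that $\chi(d_s)$ is smooth and vanishes on the preimage of $F$. Multiply $g_s$ by $(1+\lambda\chi(d_s))^2$. The area of $F$ does not change. By the monotonicity formula, a minimal surface through a fixed point has area at least a constant times $\lambda^2$. So for large $\lambda$ no minimizer meets a fixed point. We still have $g_s=(f_s)_*g_{s_0}$ on $S^k$.

*Step 1: a distinguished leaf.* Fix a lift $\widetilde F\subset X$ of $F$, with stabilizer $H\cong\pi_1F$, and let $\widetilde F'$ be the adjacent lift of $F'$. A *leaf* is a lift to $X$ of a minimizer for $g_s$. Let $L_s$ be the union of the leaves. It is closed and $\Gamma$-invariant.

In the bounded case, let $\mathcal L_s$ be the set of leaves with boundary $\partial\widetilde F$. In the closed case, let $\mathcal L_s$ be the set of leaves invariant under a subgroup $H'$ of finite index in $H$. Such a leaf separates the two ends of $X/H'$.

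In both cases the positive side of $F$ defines "above", and $\mathcal L_s$ is linearly ordered by (L2). The group $H$ preserves this order and has finite orbits. So it preserves every leaf of $\mathcal L_s$.

In the bounded case, let $T_s$ be the highest leaf of $\mathcal L_s$. It exists by (L3).

In the closed case, (L3) shows that each $\mathcal L_s$ has a leaf within a uniform distance of $\widetilde F$. So we can choose a point $x_0\in X$, fixed by an involution $\sigma\in\Gamma$, that lies above some leaf of $\mathcal L_s$ for every $s$. Let $T_s$ be the highest leaf of $\mathcal L_s$ below $x_0$. Every element of $Z(\mathcal O)$ fixes $x_0$, since it is the only fixed point of $\sigma$.

We record two properties of $T=T_s$.

(a) *If $\gamma\in\Gamma$ preserves $T$ and its sides, then $\gamma\in H$.* In the bounded case $\gamma$ preserves $\partial\widetilde F$. In the closed case a power of $\gamma$ lies in $H$, and $\gamma$ preserves the order of the disjoint planes $\gamma^n\widetilde F$. Hence $\gamma\widetilde F=\widetilde F$.

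(b) *Leaves do not accumulate on $T$ from above.* By (L3), leaves accumulating on $T$ eventually belong to $\mathcal L_s$, and in the closed case they eventually lie below $x_0$.

*Step 2: a contractible set of surfaces.* Let $\mathcal E$ be the space of contractible proper $H$-invariant surfaces $S\subset X$ such that $S/H$ is compact and two-sided, $\partial S=\partial\widetilde F'$, and $\gamma S\cap S=\emptyset$ for $\gamma\notin H$.

Let $\mathcal E_s$ consist of those $S$ that are disjoint from $L_s$ and, in the closed case, lie above $T_s$ and below $x_0$. By (L3), the set $\{(s,S):S\in\mathcal E_s\}$ is open.

By (b), a component $W$ of $X-L_s$ is adjacent to $T$ from above. By (a), $T/H$ can be attached as a boundary to the image of $W$ in $\mathcal O^\circ$. Call the resulting manifold $V$.

**Claim 2.2.** *$\mathcal E_s$ is the space of lifts of the surfaces parallel to $T/H$ in $V$. In particular it is contractible.*

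*Proof of the claim.* A parallel surface gives an element of $\mathcal E_s$, since the product region contains no singular point.

Conversely let $S\in\mathcal E_s$. The surfaces $T/H$ and $S/H$ both carry $\pi_1(X/H)$. Together with the boundary collar they form a mod 2 boundary in $X/H$. So the region $R$ between $T$ and $S$ has compact quotient $R/H$, and $\pi_1(R/H)=H$. By Lemma I.2.1, it suffices to show that $R-T\subset W$ and that $R-T$ is disjoint from its translates by $\Gamma-H$.

In the bounded case, a leaf outside $\mathcal L_s$, or a translate $\gamma S\neq S$, has its boundary outside $R$. So it cannot lie in $R$. In the closed case, a plane in $R$ with cocompact stabilizer has its stabilizer commensurable with $H$. In either case a leaf meeting $R-T$ would belong to $\mathcal L_s$, against the choice of $T$. So $R-T\subset W$.

Suppose that $\gamma(R-T)$ meets $R-T$ for some $\gamma\notin H$. Then $\gamma W=W$, and $\gamma T\neq T$ by (a). Since $\gamma R$ does not contain $T$, the connected set $R-T$ meets $\gamma S$. Thus $\gamma S\subset R$. This is impossible in the bounded case.

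In the closed case it gives $\gamma T\in\mathcal L_s$. So $W$ is the slab between $T$ and $\gamma T$, and $x_0\in W$. The involution $\sigma$ preserves $W$ and does not lie in the torsion-free group $H$. By (a), it exchanges $T$ and $\gamma T$, and $\sigma\in\gamma H$. Hence $\sigma S=\gamma S$ lies below $S$. But $x_0$ is above $S$ and $\sigma$ reverses the order, so $x_0=\sigma x_0$ is below $\sigma S$. This contradiction proves the claim. ∎

*Step 3: conclusion.* Choose $S\in\mathcal E_{s_0}$. Then $f_s(S)\in\mathcal E_s$ for $s\in S^k$. By (K3), the map $s\mapsto f_s(S)$ extends to a map $D^{k+1}\to\mathcal E$. By isotopy extension, the family $(f_s)$ is homotopic into the stabilizer of $S$ in $Z(\mathcal O)$.

This stabilizer fibres over $Z(S/H)$. Its fibre is equivalent to the product of the groups $Z$ of the pieces of $\mathcal O$ cut along $S/H$. So the stabilizer is contractible, and $(f_s)$ is null-homotopic. ∎

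### 3. The sufficiently large case

**Proposition 3.1.** *If $\partial M\ne\emptyset$, then $Z(\mathcal O)$ is contractible.*

*Proof.* Let $h(M)$ be the maximal number of disjoint, pairwise non-parallel, closed incompressible surfaces in $M$. It is finite by Haken's theorem [He, Ch. 13]. Let $c(M)$ be the sum of $2g-1$ over the boundary components of genus $g\geq1$. We use lexicographic induction on $(h,c)$. Pieces without singular points are covered by (K2).

Let $M'$ be a piece of $M$ cut along a $\pi_1$-injective surface, all of whose components have boundary. Closed incompressible surfaces of $M'$ remain incompressible in $M$. A product region in $M$ between two of them misses $\partial M$, so it contains no component of the cutting surface. Hence $h(M')\le h(M)$.

The inequality is strict if $\partial M$ is incompressible and some component $S_0$ has $[\partial S_0]\neq0$ in $H_1(\partial M)$. Indeed, take a boundary component met by $S_0$. If it were parallel to a closed surface in $M'$, then $S_0$ would lie in the product region, and $[\partial S_0]$ would vanish.

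If $M$ is a ball, then $\tau$ is conjugate to $-1$ [Li, DL], and the Cone Theorem applies.

If $\partial M$ is compressible, the loop theorem gives a disc $F\subset\mathcal O^\circ$ with essential boundary. Cutting along any disc with that boundary lowers $c$. So Proposition 2.1 applies.

In the remaining case, $H^1(M;\mathbb Q)\to H^1(\partial M;\mathbb Q)$ is non-zero. Choose an integral class $u$ with $\tau^*u=\pm u$ that is non-zero on $\partial M$. Represent it by a closed 1-form with the same symmetry, and integrate from a fixed point. This gives $p:M\to\mathbb R/\mathbb Z$ with $p\tau=\pm p$.

For generic $a$, the surface $p^{-1}\{a,-a\}$ projects to a two-sided surface in $\mathcal O^\circ$. Compress the latter until it is $\pi_1$-injective. The oriented boundary of $p^{-1}(a)$ does not change. So some component $F$ has a lift $S_0\subset M$ with $[\partial S_0]\ne0$. Cutting along any surface as in Proposition 2.1 then lowers $h$. ∎

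**Proposition 3.2.** *If $M$ is closed and not hyperbolic, then $Z(\mathcal O)$ is contractible.*

*Proof.* By Propositions 2.1 and 3.1, it suffices to find a surface $F$.

If $M$ is not geometric, its characteristic tori can be chosen $\tau$-invariant [MS, Thm. 8.6]. Take the image of a boundary component of an invariant regular neighborhood of these tori.

If $M$ is geometric, then $\tau$ preserves a geometric structure [MS, Thm. 2.1]. Its differential at a fixed point is $-1$. So the model is a symmetric space, namely $\mathbb H^2\times\mathbb R$ or $\mathbb E^3$. In the flat case the linear holonomy of $M$ is cyclic or $(\mathbb Z/2)^2$, so it preserves a line, and so does $-1$. In both cases $\Gamma$ acts isometrically on $\mathbb R$ with unbounded orbits. Approximating the translation cocycle by a rational one makes this action discrete.

Take an equivariant function $X\to\mathbb R$. The preimage of a generic orbit gives a closed two-sided surface in $\mathcal O^\circ$, which we compress until it is $\pi_1$-injective. In a finite cover of $M$, some component is non-zero in rational homology. Since that cover is aspherical, this component is not a sphere. Its image is the required $F$. ∎

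### 4. The hyperbolic case

Let $M$ be closed and hyperbolic. By [DL] we may assume that $X=\mathbb H^3$ and that $\Gamma$ acts isometrically. We use the following result of Bamler and Kleiner, and make their extension argument equivariant.

**Theorem 4.1** [BK1]. *Singular Ricci flow attaches to each metric $g$ on $M$ an open set $W_g\subset M$ and a hyperbolic metric $\check g$ on $W_g$, with these properties.*

1. *$(W_g,\check g)$ is isometric to the complement of a finite set in the hyperbolic manifold $M$.*
2. *$(W_g,\check g)=(M,g)$ if $g$ is hyperbolic.*
3. *The construction is natural under diffeomorphisms.*
4. *If $g_n\to g$, then each compact subset of $W_g$ eventually lies in $W_{g_n}$, and $\check g_n\to\check g$ smoothly on it.*

**Proposition 4.2.** *$Z(\mathcal O)$ is contractible.*

*Proof.* Let $(f_s)_{s\in S^k}$ be a family in $Z(\mathcal O)$. Pull back the hyperbolic metric by $f_s$, and extend to a family $g_s$ of $\tau$-invariant metrics over $D^{k+1}$. By naturality, $W_s=W_{g_s}$ and $\check g_s$ are $\tau$-invariant.

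Call $K\subset M$ a *core* if it is the complement of the interiors of a $\tau$-invariant finite family of disjoint balls. Removing small metric balls around the punctures of $W_s$ leaves a core. Indeed, each boundary sphere bounds a ball in $M$, and this ball cannot contain a punctured copy of $M$. So the cores in $W_s$ exhaust $W_s$, and $\pi_1W_s=\pi_1M$.

By Mostow rigidity, $\check g_s$ has a unique developing map $D_s:\widetilde W_s\to\mathbb H^3$ that commutes with $\Gamma^+$. By uniqueness it commutes with $\Gamma$. It is an embedding, it depends continuously on $s$, and $D_s=f_s$ for $s\in S^k$.

Let $K\subset W_s$ be a core. The image of $K$ under the map induced by $D_s$ is again a core. The involution on each invariant complementary ball is conjugate to $-1$ [Li, DL]. Diffeomorphisms of $S^2$ extend over the ball, and odd ones have odd extensions. So the restriction of $D_s$ over $K$ extends to an element of $Z(\mathcal O)$. The space of these extensions is contractible, by Hatcher's theorem [Ha2] and the Cone Theorem.

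We now prove the following by induction on $n$.

> Let $Q\subset D^{k+1}$ be a compact polyhedron of dimension $n$. Let $Q_i\subset Q$ be finitely many subpolyhedra, and let $C_i\subset\bigcap_{s\in Q_i}W_s$ be compact sets. Then there is a continuous family $(e_s)_{s\in Q}$ in $Z(\mathcal O)$ with $e_s=D_s$ over $C_i$ whenever $s\in Q_i$.

Triangulate $Q$ finely, with the $Q_i$ as subcomplexes. By property 4, each $n$-simplex $\Delta$ then has a core $K_\Delta\subset\bigcap_{s\in\Delta}W_s$ containing every $C_i$ with $\Delta\subset Q_i$. Apply the induction hypothesis to the $(n-1)$-skeleton, with the additional pairs $(\partial\Delta,K_\Delta)$. Restriction to $K_\Delta$ is a fibration with contractible fibres. So the family extends over $\Delta$, agreeing with $D_s$ over $K_\Delta$.

Taking $Q=D^{k+1}$ and $(Q_1,C_1)=(S^k,M)$ extends $(f_s)$ over the disc. ∎

This proves Theorem A for all orbifolds without axes.

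## CHAPTER V. ORBIFOLDS WITH AXES

### 1. Standard diffeomorphisms

In this section $\mathcal O$ is closed and $\Gamma$ has an axis. Either $X$ is contractible, or $X=S^3$ and $\Gamma\subset O(4)$. We write $Z(\Gamma)$ for $Z(X/\Gamma)$.

Let $\Lambda$ be the union of the axes. A *vertex* is a point on two axes. If $X$ is contractible, Smith theory shows that axes are proper lines and that each vertex is the only fixed point of its stabilizer. In that case there are at least two axes, because $\Gamma$ is not virtually cyclic.

Fix an invariant metric, round if $X=S^3$. Let $N$ be an invariant neighborhood of $\Lambda$, made of small balls around the vertices and thinner tubes around the edges. Put $Y=X-\operatorname{int}N$, with universal cover $\widehat Y$.

The manifold $Y$ is irreducible, because axes are either non-compact or great circles that pairwise meet or link. It follows that $Y$ is aspherical. By Chapter IV, $Z(Y/\Gamma)$ is contractible.

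A diffeomorphism of $N$ is *standard* if it is the identity on the balls and has the following form on each tube: parallel translation by a constant $t$ along the axis, followed by rotation of the normal discs by a smooth angle function $\theta$. Here $t=0$ if the axis contains a vertex.

Let $Z'(\Gamma)\subset Z(\Gamma)$ consist of the elements that are standard on $N$. Let $Z^*(\Gamma)$ be the open subgroup of elements that fix all vertices and preserve the orientations of $X$ and of all axes.

**Lemma 1.1.** *The inclusion $Z'(\Gamma)\subset Z^*(\Gamma)$ is a homotopy equivalence. If $X$ is contractible, then $Z^*(\Gamma)=Z(\Gamma)$.*

*Proof.* At a vertex, the equivariant linear maps preserving every half-axis form a convex set. So a family in $Z^*(\Gamma)$ can be made the identity on the balls. Convex interpolation then makes it the identity on the edges, and a translation on each axis without vertices. Polar decomposition makes the normal derivatives orthogonal. Uniqueness of tubular neighborhoods now makes the family standard.

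If $X$ is contractible, an element of $Z(\Gamma)$ preserves each axis and fixes each vertex. It commutes with a translation along each axis, so it preserves the orientation of the axis. It is properly homotopic to the identity, so it preserves the orientation of $X$. ∎

Let $\mathfrak a(\Gamma)$ be the vector space of $\Gamma$-invariant data $a=(t,\theta)$, with $\theta$ real-valued and zero near the balls. Each $a$ defines a standard map $\psi_a$. This identifies $\mathfrak a(\Gamma)$ with the universal cover of the identity component of the group of equivariant standard maps. Lifting the path $(\psi_{ua})_{u\in[0,1]}$ gives a diffeomorphism $\hat\psi_a$ of $\partial\widehat Y$.

Let $\widehat Z(\Gamma)$ be the group of triples $(f,a,\hat f)$, where $f\in Z'(\Gamma)$, $a\in\mathfrak a(\Gamma)$, $f|_N=\psi_a$, and $\hat f$ is a lift of $f|_Y$ that equals $\hat\psi_a$ on $\partial\widehat Y$.

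**Lemma 1.2.** (i) *$\widehat Z(\Gamma)$ is contractible, and the projection $p:\widehat Z(\Gamma)\to Z'(\Gamma)$ is a covering of the identity component.*

(ii) *Conjugation defines an action of $\Gamma/\Gamma^+$ on $\widehat Z(\Gamma^+)$, whose fixed group is $\widehat Z(\Gamma)$.*

*Proof.* The map $\hat f$ commutes with all lifts of elements of $\Gamma$, because it does so on $\partial\widehat Y$. Applying this to $\Gamma^+$ shows that the action in (ii) is well defined. Its fixed triples are those with $f$ and $a$ invariant under $\Gamma$.

The projection to $\mathfrak a(\Gamma)$ is a fibration, and its fibre over $0$ is equivalent to $Z(Y/\Gamma)$. So $\widehat Z(\Gamma)$ is contractible. Finally, $p$ is a local isomorphism at the identity. ∎

### 2. Connectedness

**Proposition 2.1.** *If $X$ is contractible and $\Gamma=\Gamma^+$, then $Z(\Gamma)$ is connected.*

The quotient $E=Y/\Gamma$ is a compact orientable irreducible manifold. Let $P\subset\partial E$ be the union of the pairs of pants around the vertices. It is incompressible, because meridians are non-trivial in $\Gamma$.

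**Lemma 2.2.** (i) *Every incompressible annulus in $E$ with boundary in $P$ is parallel into $\partial E$.*

(ii) *Every incompressible torus in $E$ that is not boundary parallel is $\pi_1$-injective in $\Gamma$.*

*Proof.* Consider a sphere in $\mathcal O$ with two cone points. It lifts to a sphere in $X$ meeting $\Lambda$ twice, which bounds a ball. Every axis entering the ball crosses its boundary twice. So the ball meets $\Lambda$ in one arc, and this arc is unknotted in the quotient by the Smith conjecture [MB]. Applying this to an annulus capped off with two meridian discs gives (i).

If (ii) fails, the equivariant loop theorem [MY2] gives a compressing disc with one cone point. Compression yields a sphere as above. Depending on the side of its ball, the torus bounds either a solid torus with singular core or the exterior of an unknotted arc. Both are excluded. ∎

We apply the torus decomposition and Thurston's hyperbolization theorem for pared manifolds [JS, Jo, Ka1]. Note that $E$ is not the product of a pair of pants with an interval having $P$ as its ends, since $\Gamma$ would then be finite. By Lemma 2.2(i), we obtain a family $\mathcal T$ of tori, unique up to isotopy, that cuts $E$ into pieces $E_j$ of two kinds:

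- Seifert fibered pieces disjoint from $P$;
- hyperbolic pieces of finite volume, with geodesic boundary $P\cap E_j$ and cusps at the rest of the boundary.

By Lemma 2.2(ii), $\mathcal T$ lifts to a family of planes. They cut $X$ into contractible pieces $X_j$, with stabilizers $\Gamma_j$. No $\Gamma_j$ is virtually cyclic. Put $Y_j=X_j\cap Y$.

**Lemma 2.3.** *If $f\in Z'(\Gamma)$, then $f|_Y$ is equivariantly isotopic to the identity.*

*Proof.* After an isotopy in the interior of $Y$, $f$ preserves the family of planes. As in the proof of Theorem 2, the dual tree has no terminal vertex. So it is the convex hull of any orbit. Since $f$ preserves each axis, it fixes an orbit of vertices, and hence the whole tree. By (K1) we may assume that $f$ is the identity on the planes.

It suffices to isotope each $f|_{Y_j}$ equivariantly to the identity, with no condition on the boundary. Indeed, on each plane such an isotopy traces a loop in a group that is contractible by (K1). So the isotopies can be adjusted to match. If $X_j$ contains no axis, we use (K2). We now assume that it contains one.

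*Case 1: $E_j$ is Seifert fibered.* The fibre is not a meridian, since otherwise $\Gamma_j$ would normalize a rotation and be virtually cyclic. So the fibration extends over the tubes. The contractible manifold $X_j$ is then fibered by lines over a contractible surface $B$.

Killing a power of a meridian in $\pi_1E_j$ does not give a virtually cyclic group. So $E_j$ is not a solid torus or an $I$-bundle over a torus or Klein bottle. Its fibration is therefore unique up to isotopy [JS, Jo], and we may assume that $f|_{Y_j}$ preserves it.

Extend the induced map of the base equivariantly over the discs of $B$ corresponding to the tubes. By (K1) it is equivariantly isotopic to the identity. The isotopy fixes the centres of the discs, so it can be chosen to preserve the discs. Lift it using an invariant connection. Now $f$ maps each fibre to itself, preserving its orientation. Linear interpolation along the fibres finishes this case.

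*Case 2: $E_j$ is hyperbolic.* By Mostow–Prasad rigidity and [Wa], $f|_{Y_j}$ is equivariantly isotopic to an isometry $\varphi$ commuting with $\Gamma_j$. We show that $\varphi=\mathrm{id}$.

If $E_j$ meets $P$, then the isometry of $E_j$ induced by $\varphi$ is isotopic to the identity on a geodesic thrice-punctured sphere. So it is the identity, and $\varphi\in\Gamma_j$. Since $\varphi$ preserves every edge at a vertex, $\varphi=\mathrm{id}$.

Suppose that $E_j$ misses $P$. The group $\operatorname{Isom}(E_j)$ is finite, so some power $z=\varphi^n$, $n\geq1$, is a central element of $\Gamma_j$.

Assume that $z$ has infinite order. The orbifold $X_j/\Gamma_j$ has a finite regular manifold cover [BLP]. This cover is Seifert fibered, with a power of $z$ carried by the fibre [JS, CJ, Ga1]. The fibration can be chosen invariant under the deck group [MS, Thm. 2.2]. Since $z$ is central, $\Gamma_j$ preserves the orientation of the fibres. So a rotation fixes the fibre through each of its fixed points, and the axes are fibres. Then $E_j$ is Seifert fibered, a contradiction.

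So $\varphi$ has finite order. If $X_j$ has a boundary plane, then $\varphi$ acts on it as a Euclidean isometry commuting with a lattice. This is a translation of finite order, so $\varphi=\mathrm{id}$.

Otherwise $X_j=X$. If $\varphi\ne\mathrm{id}$, some power of prime order acts on each boundary cylinder of $Y$ by a non-trivial rotation. It extends radially to a periodic homeomorphism of $X$ having each axis as a component of its fixed set. There are at least two axes, which contradicts Smith theory. ∎

*Proof of Proposition 2.1.* Consider the inclusion of the standard maps into all equivariant diffeomorphisms of $\partial Y$.

It is injective on $\pi_0$. Indeed, a component of the standard maps is determined by twisting numbers about meridians, and these Dehn twists are independent in the mapping class group of $\partial E$.

It is onto on $\pi_1$. A component of $\partial E$ of genus at least two contributes no loops [EE]. Over a torus component, the loops that lift to the cylinders of $\partial Y$ are represented by meridional rotations.

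So the isotopy of Lemma 2.3 can be deformed, with fixed ends, to one that is standard on $\partial Y$. It then extends over $N$. We conclude by Lemma 1.1. ∎

### 3. Proof of Theorem A

*Closed orbifolds.* By Chapter IV we may assume that there is an axis. By Lemma 1.1 and Proposition 2.1, the map $p:\widehat Z(\Gamma^+)\to Z'(\Gamma^+)$ is onto. We show that it is injective.

Let $(\mathrm{id},a,\hat f)$ be in the kernel. Then $t=0$, $\theta$ takes values in $2\pi\mathbb Z$, and $\hat f\in\pi_1Y$. If there is a vertex, then $\hat f$ has a fixed point and is trivial. Otherwise $\hat f$ is conjugate to a power of the meridian of each axis. Comparing linking numbers with two different axes shows that $\hat f$ is trivial. Meridians have infinite order in $\pi_1Y$, so $\theta=0$ in both cases.

Thus $p$ is an isomorphism. Taking fixed groups of $\Gamma/\Gamma^+$ gives $\widehat Z(\Gamma)\cong Z'(\Gamma)$. By Lemmas 1.1 and 1.2, $Z(\Gamma)$ is contractible.

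*Orbifolds with boundary.* We use Davis' reflection trick [Da]. Choose an invariant flag triangulation of $\partial X$, and regard its dual 2-cells as the faces of a manifold with corners. Let $W$ be the associated right-angled Coxeter group. Reflecting $X$ in its faces gives a contractible manifold $X^\sharp$, on which $W\rtimes\Gamma$ acts smoothly, properly and cocompactly. The quotient $\mathcal O^\sharp$ is closed, so $Z(\mathcal O^\sharp)$ is contractible.

An element of $Z(\mathcal O^\sharp)$ preserves every wall. So it maps the chamber $X$ to a chamber $wX$ with the same walls, and $w$ is central in $W$. No face meets all the others, so $w=1$.

Now restrict successively to germs along the vertices, the edges and the faces of $\partial X$. Each restriction is a fibration with contractible base, by convexity for the vertices and edges, and by (K1) for the faces. The last fibre is the group of equivariant diffeomorphisms of $X$ that are the identity near $\partial X$. Hence $Z(\mathcal O)\simeq Z(\mathcal O^\sharp)$. ∎

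### 4. Proof of Theorem B

By [CL] we may assume that there is $\tau\in\Gamma-\Gamma^+$. Let $K\subset K^+$ be the centralizers of $\Gamma$ and $\Gamma^+$ in $O(4)$.

*Case 1: there is no axis.* Every element of $\Gamma-\Gamma^+$ has a fixed point, so its square is trivial. It is therefore $\pm r$ for a reflection $r$. If two different reflections $r,r'$ occurred, then the product $\pm rr'$ or its square would have an axis. Hence $\Gamma\subset\{\pm1,\pm r\}$ and $K=O(3)\times O(1)$.

If $r\in\Gamma$, restrict $Z(\Gamma)$ to the mirror of $r$ and its pair of sides. If $\Gamma=\{1,-r\}$, let $Z(\Gamma)$ act on the frames at the two fixed points. In both cases $K$ maps by an equivalence to the base of the resulting fibration (by [EE] in the first case). The fibre is equivalent to $Z(D^3)$ or $Z(D^3/\pm1)$, so it is contractible.

*Case 2: there is an axis.* The identity component $T$ of $K^+$ is a torus contained in $Z'(\Gamma^+)$. By [CL], $K^+\to Z(\Gamma^+)$ is an equivalence. So, by Lemmas 1.1 and 1.2, $p^{-1}(T)\subset\widehat Z(\Gamma^+)$ is the Lie algebra $\mathfrak t$ of $T$. The kernel of $p$ is a lattice $\mathfrak l\subset\mathfrak t$.

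By Lemma 1.2, the identity components of $K$ and $Z'(\Gamma)$ are $\mathfrak t^\tau/\mathfrak l^\tau$ and $\widehat Z(\Gamma)/\mathfrak l^\tau$. So $K\to Z(\Gamma)$ is an equivalence on identity components.

It is injective on $\pi_0$. Indeed, an element of $K$ in the identity component of $Z(\Gamma)$ lies in $T$ and has a $\tau$-invariant lift. This lift belongs to $\mathfrak t^\tau$.

Finally, let $f\in Z(\Gamma)$. Its component in $Z(\Gamma^+)$ contains a unique component $kT$ of $K^+$. We must show that the component of $f$ in $Z(\Gamma)$ meets $K$.

Write $f=ku$, with $u$ in the identity component of $Z(\Gamma^+)$. The element $k^{-1}\tau(k)$ lies in $T$, where $\tau$ acts by conjugation. Thus $u$ conjugates $\Gamma$ to the orthogonal group $k^{-1}\Gamma k$, which has the same axes and preserves $N$. The normalization of Lemma 1.1 commutes with isometries of source and target. So we may assume that $u\in Z'(\Gamma^+)$.

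Let $\hat u$ be a lift of $u$ to $\widehat Z(\Gamma^+)$. Since $\tau(f)=f$, we have $\tau(u)\in Tu$. Hence $\tau(\hat u)=\lambda\hat u$ for some $\lambda\in\mathfrak t$. Applying $\tau$ again gives $\tau(\lambda)=-\lambda$. Therefore $(\lambda/2)\hat u$ is $\tau$-invariant, and its image $v$ lies in the identity component of $Z(\Gamma)$. The element $fv^{-1}=k\,p(-\lambda/2)$ is orthogonal and commutes with $\Gamma$, so it belongs to $K$. ∎
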